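\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\F{\mathbb F}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cI{\mathcal I}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\bK{\mathbf K}
\def\bk{\mathbf k}
\def\fa{\mathfrak a}
\def\fm{\mathfrak m}
\def\pole{\operatorname{pole}}
\def\err{\mathrm{err}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\title{Dimension Bounds in Function Fields and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{function field, geometry of numbers, determinant method, Hasse derivatives, modular hyperbolas, modular inversions, modular roots}
\subjclass[2020]{11T06, 11H06, 11D45, 14G05}

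\begin{document}

\begin{abstract}
The solutions of degree less than $m$ to a system of equations over $\F_q[T]$ are the $\F_q$-points of a scheme $X$. B\'ezout's theorem bounds their number by $C^mq^{\dim X}$, which is close to the truth only when $q$ is large. We prove the bound $q^{\dim X+o(m)}$ for every fixed $q$, in every characteristic and with no smoothness assumption. As an application, we replace the exponent $1/3$ in the function field version of Heath-Brown's estimate for modular hyperbolas by the optimal exponent $1/2$. We also obtain optimal bounds for all additive energies of modular inverses and modular roots from arbitrary intervals, improving results of Bagshaw and Kerr.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The usual way to bound the number of solutions to a congruence with variables in short intervals is to lift it to an equation, using a short vector in a suitable lattice. A basic example is
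$$
\frac1x+\frac1y\equiv\lambda\Mod{P},\qquad 1\le x,y\le H,
$$
for a prime $P\nmid\lambda$. An argument of Heath-Brown \cite{HB} shows that there are $H^{o(1)}$ solutions when $H\le P^{1/3}$. For the hyperbola $xy\equiv\lambda$ in an arbitrary square of side $H$, Cilleruelo and Garaev \cite{CG} proved the same bound for $H<P^{1/4}$ and conjectured it for $H<P^{1/2}$.

Bagshaw and Kerr \cite{BK} developed Mahler's geometry of numbers \cite{Mah} in order to carry such arguments over to $\F_q[T]$. They applied it to points on curves, Kloosterman equations and modular square roots, and they singled out the improvement of the exponent $1/3$ as an important open problem. Over both $\mathbb Z$ and $\F_q[T]$, lifting gives the expected bounds only for intervals much shorter than the conjectured ones.

Over $\F_q[T]$ there is a second approach. If the coefficients of the unknown polynomials are treated as variables, the solutions of degree less than $m$ become the $\F_q$-points of a scheme $X$, whose dimension is often easy to bound. But $X$ lies in a space of dimension proportional to $m$, and its degree may be exponentially large. B\'ezout's theorem therefore only gives
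\begin{equation}\label{eq:bezout}
|X(\F_q)|\le C^mq^{\dim X}.
\end{equation}
To make the loss smaller than $q^{\varepsilon m}$, one must take $q$ large in terms of $\varepsilon$; see for example Glas \cite{Gl}. A similar loss occurs in cohomological estimates, such as those of Sawin and Shusterman \cite{SS}.

We show that $C^m$ in \eqref{eq:bezout} can always be replaced by $q^{o(m)}$. Thus upper bound problems of this kind reduce, for each fixed $q$, to the computation of a dimension.

The closest earlier result that we know is due to Bag, Baier, Chakraborty and Lynch \cite{BBCL}. They use an auxiliary function built from Hasse derivatives to remove the B\'ezout loss in a counting problem arising from the large sieve, in which the points counted have invertible Jacobian. Several other ideas in our proof have precedents. The determinant method goes back to Bombieri and Pila \cite{BP}. Derivatives of the unknowns serve as extra interpolation variables in the work of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} on list decoding. The logarithmic gain from giving the $s$-th derivative weight $s$ is the mechanism behind Demailly's theorem on jet differentials \cite{Dem}. The slope arguments in Section~\ref{sec:derivations} are modelled on the theory of foliations in positive characteristic \cite{Ek,Miy}.

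\subsection{Overview}
The paper is organised as follows.
\begin{enumerate}
\item Section~\ref{sec:results} states the results and Section~\ref{sec:prelim} collects preliminaries.
\item Section~\ref{sec:det} uses a determinant method to bound the number of solutions in terms of short vectors in tangent lattices.
\item Tangent spaces do not determine $\dim X$, since $X$ may be non-reduced and first derivatives do not detect $p$-th powers. Section~\ref{sec:derivations} shows how to extend a deformation of order $R$ to one of order $pR$.
\item Section~\ref{sec:main} combines these two sections. A large set of solutions yields many independent deformations of high order, and these force $\dim X$ to be large.
\item Sections~\ref{sec:curves} and~\ref{sec:energy} contain the applications. They use only the statement of the main theorem.
\end{enumerate}

\subsection{Notation}
Let $q$ be a fixed power of a prime $p$ and let $K=\F_q(T)$, with the absolute value $|g|=q^{\deg g}$ and completion $K_\infty$. For a place $v$ of $K$, including the infinite place, $\pole_v(g)\ge0$ is the order of the pole of $g$ at $v$. We write $\cI_m$ for the set of polynomials of degree less than $m$, and $\cI_m(s)=s+\cI_m$. The letter $F$ denotes a modulus in $\F_q[T]$ of degree $r$. A \emph{box} is a set of the form $\{w\in\F_q[T]^n:\deg w_j\le m_j\}$.

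The Hasse derivatives $u^{[s]}$ of $u\in K$ are defined by
$$
u(T+t)=\sum_{s\ge0}u^{[s]}t^s .
$$
They satisfy $|u^{[s]}|\le|u|$, and they are polynomials when $u$ is.

\section{Statements of results}\label{sec:results}

\subsection{Counting by dimension}
Let $f_1,\dots,f_n\in\F_q[T][x_1,\dots,x_n]$ have degree at most $d$ in $x$, with coefficients of degree at most $m$. Let $0\le m_1,\dots,m_n\le m$. Expanding
$$
f_1(x)=\dots=f_n(x)=0,\qquad \deg x_i<m_i,
$$
in powers of $T$ gives equations in the coefficients of the $x_i$. These define a scheme $X\subseteq\mathbb A^{m_1+\dots+m_n}$ over $\F_q$. Since we allow $f_i=0$ and $m_i=0$, the numbers of equations and unknowns need not agree. A congruence modulo $F$ is included by introducing the quotient as a new unknown.

\begin{thm}\label{thm:main}
Fix $q,n,d$ and $\varepsilon>0$. For all sufficiently large $m$, every $X$ as above and every $D\ge0$,
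$$
|\{\sigma\in X(\F_q):\dim_\sigma X\le D\}|\le q^{D+\varepsilon m}.
$$
In particular, $|X(\F_q)|\le q^{\dim X+o(m)}$.
\end{thm}

Here $\dim_\sigma X$ is the Krull dimension at $\sigma$. Some loss is necessary: for $\lambda\ne0$ the equation $x_1x_2=\lambda$ defines a scheme of dimension at most $1$, whose $\F_q$-points correspond to divisors of $\lambda$. Our proof gives no rate for the $o(m)$ term, and it does not apply over $\mathbb Z$.

By the Lang--Weil estimate, upper bounds over large fields now descend to every field.

\begin{cor}
Suppose $|X(\F_{q^j})|\ll q^{jD}$ as $j\to\infty$, with an implied constant depending arbitrarily on $X$. Then $|X(\F_q)|\le q^{D+o(m)}$.
\end{cor}

The theorem also applies to a fixed quasi-projective variety $U$ over $K$. The points of $U(K)$ of height $q^m$ are parametrised by a variety $\mathrm{Sec}_m(U)$, whose punctured affine cone is open in a scheme $X$ as above. Hence there are at most $q^{\dim\mathrm{Sec}_m(U)+o(m)}$ such points. So the upper bound predicted by Batyrev and Manin holds, for any $q$, whenever these spaces have the expected dimension.

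\subsection{Points on curves in boxes}

\begin{thm}\label{thm:curves}
Let $F\in\F_q[T]$ have degree $r$, and let $\Phi\in\F_q[T][x,y]$ have fixed degrees $a\ge1$ in $x$ and $b\ge1$ in $y$. Suppose that one of the following holds.
\begin{enumerate}
\item[(i)] $\Phi=xy-\lambda$ with $\gcd(\lambda,F)=1$.
\item[(ii)] $F$ is squarefree, the coefficient of $x^ay^b$ is coprime to $F$, and at no root of $F$ does the curve $\Phi=0$ contain a horizontal or vertical line over $\overline{\F}_q$.
\end{enumerate}
Then for all $0\le m,n\le r$ and $s_1,s_2\in\F_q[T]$, the congruence $\Phi(x,y)\equiv0\Mod F$ has at most
$$
q^{o(r)}\bigl(q^{m+n-r}+1\bigr)
$$
solutions $(x,y)\in\cI_m(s_1)\times\cI_n(s_2)$.
\end{thm}

Case (i) with $m=n\le r/2$ is the function field analogue of \cite[Conjecture~1]{CG}, with $q^{o(r)}$ in place of $q^{o(m)}$. Here and below, this distinction matters only when $m=o(r)$.

If $\gcd(\lambda,F)=1$, then $1/x+1/y\equiv\lambda$ implies $(x-\lambda^{-1})(y-\lambda^{-1})\equiv\lambda^{-2}$. Hence this congruence has $q^{o(r)}$ solutions in $\cI_m^2$ for all $m\le r/2$. Averaging over $\lambda$ shows that the exponent $1/2$ is best possible.

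\subsection{Kloosterman equations and modular roots}
For a set $\cS$ of residues modulo $F$, let $E_k(\cS)$ be the number of solutions to
$$
u_1+\dots+u_k\equiv u_{k+1}+\dots+u_{2k}\Mod F,\qquad u_i\in\cS .
$$

\begin{thm}\label{thm:energy}
Fix $k\ge1$ and an integer $j\ne1$ not divisible by $p$. Let $F$ be irreducible of degree $r$, let $m\le r$ and let $s\in\F_q[T]$. Let $\cS$ be the set of residues $u$ such that $u^j$ is congruent to an element of $\cI_m(s)$. Then
$$
E_k(\cS)\le q^{o(r)}\bigl(q^{km}+q^{2km-r}\bigr).
$$
\end{thm}

Every set of $q^m$ residues has energy at least $\max\{q^{km},q^{2km-r}\}$, so this is the optimal shape.

The case $j=-1$ concerns the Kloosterman equations of Bourgain and Garaev \cite{BG}. For $s=0$ and any modulus, \cite{BK} gives the bound $q^{o(m)}(q^{km}+q^{(3k-1)m-r})$. For general $s$ it gives $q^{km+o(m)}$ for $m$ up to about $r/(4k^2)$, improving \cite{SZ}. Theorem~\ref{thm:energy} extends the latter range to $m\le r/k$. The estimates of \cite{SS} give this case with an extra factor $C^r$.

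The case $j=2$ concerns modular square roots. For $k=2$, the term $q^{4m-r}$ replaces the term $q^{7m/2-r/2}$ in \cite{BK,BS}. For $k=4$, the bound of \cite{BK} is never smaller than $q^{5m}$, whereas we obtain $q^{4m+o(r)}$ for all $m\le r/4$.

\section{Miscellaneous preliminaries}\label{sec:prelim}

Weil restriction from $\F_q$ to $\F_p$ preserves the shape of the system in Theorem~\ref{thm:main} and its set of solutions. It multiplies local dimensions by $\log_pq$. We therefore assume $q=p$ until the end of Section~\ref{sec:main}.

For a power $h$ of $p$, each $g\in K$ can then be written uniquely as $\sum_{0\le i<h}T^ig_i^h$. We call the $g_i$ the \emph{components of level $h$}, or just the \emph{components} when $h=p$. They are integral at every place where $g$ is, and $\deg g_i\le(\deg g)/h$. Expanding $g(T+t)$ shows that
\begin{equation}\label{eq:levels}
\{g^{[s]}:jh\le s<(j+1)h\}\quad\text{and}\quad\{(g_i^{[j]})^h:0\le i<h\}
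\end{equation}
are related by an invertible matrix over $K$ that does not depend on $g$.

\subsection{Lattices}
We use the following consequence of Cramer's rule. A solvable linear system of bounded size over $\F_p[T]$, with coefficients of degree $O(m)$, has a solution of degree $O(m)$.

\begin{lem}\label{lem:dual}
Let $A$ be a matrix of bounded size over $\F_p[T]$, with $n$ columns and entries of degree $O(m)$. Let $m_1,\dots,m_n,\mu$ be integers of size $O(m)$. Suppose that $w_1=0$ for all $w\in\F_p[T]^n$ with $Aw=0$ and $\deg w_j\le m_j+\mu$. Then for some $L=O(m)$ there are at most $n+1$ triples of rows $\ell_i,c_i,\omega_i$ and scalars $\beta_i$ over $\F_p[T]$, all of degree $O(m)$, such that
\begin{equation}\label{eq:frame}
\begin{gathered}
T^L\ell_i+c_iA=\omega_i,\qquad \deg\omega_{ij}\le L-m_j-\mu,\\
\sum_i\beta_i\ell_i=(1,0,\dots,0).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
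Put $\|w\|=\max_jp^{-m_j-\mu}|w_j|$. The lattice $\ker A\cap\F_p[T]^n$ has an orthogonal basis $w^{(1)},\dots,w^{(\rho)}$ attaining its successive minima \cite{Mah}, and these vectors have degree $O(m)$. The lattice is saturated, so there are polynomial rows $\ell_i$ with $\ell_iw^{(j)}=\delta_{ij}$. The row
$$
\ell_0=(1,0,\dots,0)-\sum_iw^{(i)}_1\ell_i
$$
vanishes on $\ker A$, and only indices with $\|w^{(i)}\|>1$ occur in the sum.

For these indices and for $i=0$, we have $|\ell_iw|\le\|w\|$ on the kernel of $A$ over $K_\infty$. By the ultrametric Hahn--Banach theorem, there is a row $c_i'$ over $K_\infty$ with $|(\ell_i+c_i'A)w|\le\|w\|$ for all $w$. Its entries may be taken of size $p^{O(m)}$. Truncating them to have denominator $T^L$, for a large enough $L=O(m)$, preserves the inequality.
\end{proof}

\begin{lem}\label{lem:reduced}
Let $\Lambda\subseteq\F_p[T]^n$ be a submodule and $\cB$ a box. There is a box $\cB'$ with $\cB=(\Lambda\cap\cB)\oplus\cB'$. The module generated by $\Lambda\cap\cB$ is generated by at most $n$ vectors in $\cB$ of the form $T^de_j+w$, where $e_j$ is a standard basis vector and $w\in\cB'$.
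\end{lem}

\begin{proof}
Order the monomials $T^de_j$ lexicographically by $(d-m_j,j)$. If an element of $\Lambda\cap\cB$ has leading monomial $T^de_j$ with $d<m_j$, then its product with $T$ is still in $\cB$. So the leading monomials are the $T^de_j$ with $d_j\le d\le m_j$, for some $d_j\le m_j+1$. Take $\cB'=\{\deg w_j<d_j\}$ and cancel leading monomials successively.
\end{proof}

\subsection{Deformations and dimension}

\begin{lem}\label{lem:mult}
Let $X\subseteq\mathbb A^N$ be defined over $\F_p$ by equations of degree at most $d$, and let $\sigma\in X(\F_p)$. Suppose $X$ has a point over $\F_p[\xi_1,\dots,\xi_l]/(\xi)^R$ which reduces to $\sigma$ and whose $l$ linear coefficients are linearly independent. Then $R^{\,l-\dim_\sigma X}\le d^N$.
\end{lem}

\begin{proof}
Work over $\overline\F_p$. After cutting with $\dim_\sigma X$ generic hyperplanes through $\sigma$, and decreasing $l$ by the same amount, we may assume that $\sigma$ is isolated. Let $J$ be generated by $N$ generic linear combinations of the equations. Then $\sigma$ is an isolated zero of $J$, of multiplicity at most $d^N$ by B\'ezout's theorem. In suitable formal coordinates $w$ at $\sigma$, we have $J\subseteq(w_{l+1},\dots,w_N)+(w)^R$. The latter ideal has Hilbert--Samuel multiplicity $R^l$.
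\end{proof}

\subsection{Generic points}
A \emph{family} is a sequence $S=(S_m)$ of non-empty finite sets, indexed by infinitely many positive integers $m$. A \emph{variable} is a function on $S$ whose values on $S_m$ are polynomials of degree $O(m)$.

A \emph{generic point} of $S$ is an ultrafilter $\cU$ on $\bigsqcup S_m$ containing every $S'$ with $|S'_m|/|S_m|\to1$. Every $S'\in\cU$ then satisfies
\begin{equation}\label{eq:large}
\limsup_{m\to\infty}|S'_m|/|S_m|>0.
\end{equation}
Let $\bK$ be the ultrapower of $K$ along $\cU$. Its \emph{constants} are the classes of functions that depend only on $m$.

A condition is \emph{internal} if it is imposed pointwise on a member of $\cU$. We use the standard fact, called \emph{saturation}, that countably many internal conditions can be satisfied simultaneously if any finitely many of them can.

\section{A determinant method with derivatives}\label{sec:det}

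A \emph{system} in variables $u_1,\dots,u_n$ consists of a fixed number of equations $P(u)=0$ valid on $S$, together with integers $m_j\ge\deg u_j$ of size $O(m)$. The equations have bounded degree, and their coefficients are polynomials of degree $O(m)$ depending only on $m$. The $m_j$ may depend on the point of $S$. A \emph{tangent vector} at a point is a vector $\dot u\in\F_p[T]^n$ with
$$
\sum_j\frac{\partial P}{\partial u_j}\dot u_j=0,\qquad\deg\dot u_j\le m_j .
$$

\begin{prop}\label{prop:det}
Let $Y$ be a finite list of variables that together separate the points of each $S_m$. Attach a number $\nu(y)>0$ to each entry, and suppose that each $y\in Y$ is of one of the following types.
\begin{enumerate}
\item[(a)] $y=u^p$ for some $u\in Y$ with $\nu(y)<p\nu(u)$.
\item[(b)] $y$ is a component of some $u\in Y$ with $p\nu(y)<\nu(u)$.
\item[(c)] $y$ occurs in a system whose variables $u$ all lie in $Y$ and satisfy $\nu(u)>\nu(y)/2$. At each point, the tangent vectors with $\dot u=0$ whenever $\nu(u)>\nu(y)$ give at most $p^{D_y}$ values of $\dot y$, where $D_y$ depends only on $m$.
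\end{enumerate}
Then $|S_m|\le p^{\sum D_y+o(m)}$, the sum being over entries of type \textup{(c)}.
\end{prop}

The proof occupies this section. We may assume that the $D_y$ are integers of size $O(m)$ and, by scaling, that $\nu\le1/2$. Suppose for contradiction that $|S_m|\ge p^{\sum D_y+2\delta m}$ along a subsequence, where $\delta>0$.

\subsection{Frames}
Let $\varepsilon>0$ be small and put $\mu=\lceil\varepsilon m\rceil$. We use the pigeonhole principle freely to make integers of size $O(m)$ depend only on $m$.

Let $y$ be of type (c). Write its system as $P(a,u)=0$, where $a$ consists of the variables with $\nu>\nu(y)$, and $u_1=y$. There are $\gg p^{D_y+\mu}/m$ monic irreducibles of degree $D_y+\mu$, and each non-zero $\dot y$ is divisible by $O(1/\varepsilon)$ of them. So one of them, say $G$, divides no non-zero $\dot y$ at half or more of the points. Keep only these points.

Put $G_1=T^\mu G$ and $G_j=T^\mu$ for $j>1$. Restrict to a most popular class of the $u_j$ modulo $G_j$. This shrinks $S_m$ by a factor of at most $p^{D_y+O(\varepsilon m)}$, and gives
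$$
u_j=u_j^0+G_ju_j^\flat,\qquad\deg u_j^\flat\le m_j^\flat:=m_j-\deg G_j,
$$
with $u_j^0$ depending only on $m$. Let $A=\partial P/\partial u^\flat$. If $Aw=0$ and $\deg w_j\le m_j^\flat+\mu$, then $\dot u_j=T^{-\mu}G_jw_j$ defines a tangent vector with $\dot a=0$ and $\dot y=Gw_1$. Hence $w_1=0$. Lemma~\ref{lem:dual} now gives, at each point, a solution to \eqref{eq:frame} with $m_j^\flat$ in place of $m_j$. We call it the \emph{frame} of $y$.

We next add these frames to $Y$. Apply Lemma~\ref{lem:reduced} to the module of solutions to $T^L\ell+cA=\omega$, with the box given by the degree bounds above. This lets us take each $(\ell_i,c_i,\omega_i)$ to be a monomial vector, depending only on $m$, plus a vector $w_i$ from a box containing no non-zero solution. By the same lemma, we may take $\beta$ in a box containing no non-zero solution to $\sum\beta_i\ell_i=0$.

Append the entries of the $w_i$ and $\beta$ to $Y$, with a common value of $\nu$ smaller than all previous values. Regard \eqref{eq:frame} as a system in $a,u,w_i,\beta$, with the boxes just chosen. If $\dot a=\dot u=0$, then $\dot w_i=0$ and then $\dot\beta=0$. So the new variables are of type (c) with $D_y=0$.

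Finally, construct frames for the new variables as before, but do not add them to $Y$. We call these frames \emph{auxiliary}. The number of variables does not depend on $\varepsilon$, so we can fix $\varepsilon$ such that $|S_m|\ge p^{\delta m}$ after all these restrictions.

\subsection{Weights}
Let $0<\theta<1/2$. Choose $\gamma>0$ small in terms of $\theta$ and $\nu$, and then $\kappa>0$ small in terms of $\gamma$ and the degrees of the systems. Let $k$ be a large integer.

For a variable $u$, put $\widetilde u=\sum_{s>k}u^{[s]}t^s$. For an entry $\ell$ of a frame, put $\overline\ell=\sum_{s\le k'}\ell^{[s]}t^s$, where $k'=\lfloor\theta k\rfloor$ for auxiliary frames and $k'=k$ otherwise. We use three kinds of \emph{generators}, each with a weight.
\begin{itemize}
\item The \emph{low} generators are the $y^{[s]}$ with $y\in Y$ and $s\le k$, and the derivatives of order at most $\theta k$ of entries of auxiliary frames. They have weight $\kappa k$.
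\item The \emph{high} generators are the $y^{[s]}$ with $y\in Y$ and $s>k$. They have weight $s-\nu(y)k$.
\item The \emph{special} generators attached to $y$ of type (c) are the coefficients of $t^s$ in $\overline{\ell_i}\cdot\widetilde{u^\flat}$, for $s>k$. They have weight $s-(\nu(y)+\gamma)k$.
\end{itemize}
All generators take polynomial values of degree at most $Cm$, with $C$ independent of $k$ and $s$. A function $S_m\to K$ has \emph{weight at most $M$} if it is a $K$-linear combination of monomials in the generators of weight at most $M$.

\begin{lem}\label{lem:weights}
\textup{(i)} Each special generator is the sum of a function of smaller weight and a function bounded in absolute value by $p^{-\mu}$.

\textup{(ii)} If a high generator has weight $M$, then its $p$-th power, as a function, has weight less than $pM$.
\end{lem}

\begin{proof}
Let $y$ be of type (c). The derivative $(u_j^\flat)^{[s]}$ is a $K$-linear combination of $1$ and the $u_j^{[s']}$ with $s'\le s$, and conversely. So its weight is at most that of the generator $u_j^{[s]}$.

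Call a power series in $t$ \emph{light} if all its coefficients have weight $O(\kappa k)$. Call it \emph{negligible} if it is a sum of light series, each multiplied by one of the following:
\begin{itemize}
\item the constant $1$;
\item an entry of $\widetilde a$;
\item a product of two or more entries of $\widetilde a$ and $\widetilde{u^\flat}$;
\item $t^{k'+1}$ times an entry of $\widetilde{u^\flat}$.
\end{itemize}
For $s>k$, the coefficient of $t^s$ in a negligible series has weight at most $s-(\nu(y)+2\gamma)k$. In the first three cases this follows, respectively, from $\nu(y)\le1/2$, from $\nu(a)>\nu(y)$, and from the bound $\nu>\nu(y)/2$ for all variables of the system. The last case is clear if $k'=k$. If $k'=\lfloor\theta k\rfloor$, it holds because all entries of $u$ then have $\nu=\nu(y)$.

Substitute $T+t$ for $T$ in $P=0$, and expand in powers of $\widetilde a$ and $\widetilde{u^\flat}$. This shows that $B\widetilde{u^\flat}$ is negligible, for a light matrix $B\equiv A(T+t)\pmod{t^{k+1}}$. By \eqref{eq:frame},
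$$
\overline{\ell_i}\equiv(T+t)^{-L}(\overline{\omega_i}-\overline{c_i}B)\pmod{t^{k'+1}},
$$
and both sides are light. Therefore
$$
\overline{\ell_i}\cdot\widetilde{u^\flat}=(T+t)^{-L}\,\overline{\omega_i}\cdot\widetilde{u^\flat}+\text{negligible}.
$$
The degree bound in \eqref{eq:frame} shows that the coefficients of the first term are bounded by $p^{-\mu}$. This proves (i).

Similarly, $\widetilde{u_1^\flat}=\sum_i\overline{\beta_i}\,(\overline{\ell_i}\cdot\widetilde{u^\flat})$ up to a negligible series. So for $s>k$, the function $y^{[s]}$ has weight at most $s-(\nu(y)+\gamma-\kappa)k$. This gives (ii) for type (c).

For type (a), $y^{[s]}$ is zero or $(u^{[s/p]})^p$. Its weight is thus at most $\max\{p\kappa k,s-p\nu(u)k\}$, which is less than $s-\nu(y)k$. For type (b), \eqref{eq:levels} shows that $(y^{[s]})^p$ has weight at most $ps+p-\nu(u)k$. For large $k$ this is less than $p(s-\nu(y)k)$.
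\end{proof}

\subsection{The determinant}
Order monomials by their weight $w$, breaking ties lexicographically. Let $\cM$ be the set of monomials that are not $K$-linear combinations of smaller ones, as functions on $S_m$. This set is finite and closed under taking divisors. Its elements of weight at most $M$ form a basis for the functions of weight at most $M$.

For $\Theta\ge1$, put
$$
Z=\sum_{\alpha\in\cM}e^{-w(\alpha)/\Theta},
$$
and give $\alpha\in\cM$ the probability $e^{-w(\alpha)/\Theta}/Z$.

\begin{lem}\label{lem:degree}
The expected total degree of $\alpha\in\cM$ is at most $C_1\Theta$, where $C_1$ does not depend on $k$, $\Theta$ or $m$. The same bound holds for every subfamily of $S$.
\end{lem}

\begin{proof}
Let $n_1(\alpha)$ be the number of special factors of $\alpha$, and $n_0(\alpha)$ the number of other factors. Evaluate the elements of $\cM$ of weight at most $M$ at equally many points, chosen so that the determinant is non-zero. This determinant is a polynomial, so its absolute value is at least $1$.

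Now replace each special generator by the small function from Lemma~\ref{lem:weights}(i). This changes each monomial by a combination of elements of $\cM$ of smaller weight, so the determinant is unchanged. Hence
$$
\sum_{\alpha\in\cM,\ w(\alpha)\le M}\bigl(Cm\,n_0(\alpha)-\mu\,n_1(\alpha)\bigr)\ge0 .
$$
Integrating against $e^{-M/\Theta}\,dM$ gives $\mathbb En_1\le(C/\varepsilon)\,\mathbb En_0$.

It remains to show that $\mathbb En_0=O(\Theta)$. Since $\cM$ is closed under division, a generator of weight $M$ has exponent at least $j$ with probability at most $e^{-jM/\Theta}$. So each of the $O(k)$ low generators has expected exponent at most $\Theta/(\kappa k)$. By Lemma~\ref{lem:weights}(ii), high generators have exponent less than $p$. They contribute $O(\sum_se^{-s/(2\Theta)})=O(\Theta)$.
\end{proof}

\subsection{Counting independent monomials}
We now show that the expected degree must be much larger than $\Theta$. Choose a generic point of $S$. Let $d_h$ be the transcendence degree, over the field of all constants, of the components of level $h$ of the variables in $Y$.

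On a member of $\cU$, a transcendence basis among these components determines the point up to $O(1)$ choices. So \eqref{eq:large} gives $p^{\delta m}\ll p^{d_h(Cm/h+1)}$ for infinitely many $m$. Thus
$$
\tau:=\inf_hd_h/h>0 .
$$
Note that $\tau$ does not depend on $\theta$.

Fix a small $\zeta>0$, and put $\Theta=k/\zeta$ and $\chi(u)=-\log(1-e^{-u})$. For $\eta>0$, choose $h$ with $d_h/h<\tau+\eta$. Below, $o(1)$ refers to the limit in which first $k\to\infty$ and then $\eta\to0$.

Since $T$ is a $p$-basis both of $\bK$ and of the field of constants, $\bK$ is separable over the constants. So among the components of level $h$ there is a separating transcendence basis $z_1,\dots,z_{d_h}$. Every other component $u$ satisfies an equation $Q_u(z,u)=0$, where $J=\prod_u\partial Q_u/\partial u\ne0$. Restrict $S$ to a member of $\cU$ on which this holds.

Differentiate these equations. By induction on $j\ge1$, the $j$-th derivative of a component is a polynomial in the $z_i^{[j']}$ with $j'\ge1$, in which each monomial has $\sum j'\le j$. Its coefficients are polynomials over $K$, of degree at most $C_h(2j-1)$, in $J^{-1}$ and the components.

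\smallskip\noindent\emph{An upper bound.}
Define a second weight $w'$ as follows. Give every $y^{[s]}$ weight $s+1$, the auxiliary low generators weight $k$, and the special generators of index $s$ weight $s+k+2$. Put $Z'=\sum_{\alpha\in\cM}e^{-w'(\alpha)/\Theta}$, with the same set $\cM$.

Each special generator is a combination of monomials in the other generators whose $w'$-weight is no larger. By \eqref{eq:levels} and the preceding paragraph, the monomials in the $y^{[s]}$ with $w'\le M$ span a space of dimension at most $(M+2)^{O_h(1)}$ times the number of monomials in the $z_i^{[j]}$, $j\ge1$, with $\sum hj\le M$. Let $C_2$ be the number of entries of auxiliary frames. Since $\cM$ is linearly independent, partial summation gives
\begin{equation}\label{eq:upper}
\frac{\log Z'}{\Theta}\le\tau\int_0^\infty\chi+C_2\theta\zeta\chi(\zeta)+o(1).
\end{equation}
Here the polynomial factor is absorbed by replacing $\Theta$ with $(1+\eta)\Theta$, and we use $\sum_{j\ge1}\chi(hj/\Theta)\le(\Theta/h)\int_0^\infty\chi$.

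\smallskip\noindent\emph{A lower bound.}
Let $h'$ be the least power of $p$ exceeding $\eta^{-1/2}\Theta$. By \eqref{eq:levels}, the $y^{[s]}$ with $s<h'$ have transcendence degree $d_{h'}\ge\tau h'$. They are algebraic over the elements $(z_i^{[j]})^h$ with $j<h'/h$, which number at most $(\tau+\eta)h'$. After discarding at most $\eta h'$ of these elements, the rest are algebraically independent over the constants.

Any finite set of monomials in the remaining elements is therefore $K$-linearly independent on $S_m$ for some $m$. Otherwise the relations, one for each $m$, would give a relation with constant coefficients in $\bK$.

Let $\nu_0=\min\nu$. Put $W(s)=\kappa k$ for $s\le k$, and $W(s)=s-\nu_0k$ for $s>k$. By \eqref{eq:levels}, $(z_i^{[j]})^h$ has weight at most $W((j+1)h)$. So for a suitable $m$,
$$
\log Z\ge d_h\sum_{j=1}^{h'/h}\chi\bigl(W(jh)/\Theta\bigr)-\eta h'\chi(\kappa\zeta)-1,
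$$
and hence
\begin{equation}\label{eq:lower}
\frac{\log Z}{\Theta}\ge\tau\zeta\chi(\kappa\zeta)+\tau\int_{(1-\nu_0)\zeta}^\infty\chi-o(1).
\end{equation}

\smallskip\noindent\emph{Conclusion.}
We have $w'-w\le3k$ on each generator. Jensen's inequality and Lemma~\ref{lem:degree} give
$$
\log(Z/Z')\le\mathbb E(w'-w)/\Theta\le3C_1k .
$$
Combining this with \eqref{eq:upper} and \eqref{eq:lower}, we obtain
$$
\tau\zeta\chi(\kappa\zeta)-\tau\int_0^{(1-\nu_0)\zeta}\chi\le C_2\theta\zeta\chi(\zeta)+3C_1\zeta .
$$
Divide by $\zeta\log(1/\zeta)$ and let $\zeta\to0$. Since $\chi(u)=\log(1/u)+O(u)$, this gives $\tau\nu_0\le C_2\theta$. That is false for small $\theta$, which proves Proposition~\ref{prop:det}. \qed

\section{Lattices of derivations}\label{sec:derivations}

Fix a family $S$ and a generic point $\cU$. Let $\bk$ be a countable field of constants that are quotients of variables. We assume that it contains $T$ and is closed under taking components. From now on, a \emph{field} is a countable field between $\bk$ and $\bK$ whose elements are quotients of variables. Derivations and homomorphisms are $\bk$-linear.

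Statements about places $v$ are to be read at the points of a member of $\cU$. We write $\err_v$ for non-negative quantities with $\sum_v\err_v\deg v=o(m)$ along $\cU$.

\subsection{Short deformations}
A \emph{test ring} $A$ assigns to each point of $S$ a finite local $\F_p$-algebra with residue field $\F_p$, whose maximal ideal satisfies $\fm^R=0$ for a fixed $R$. Let $A_\bK$ be the ultraproduct of the rings $K\otimes A$. The pole order of an element of $K\otimes A$ is the largest pole order of its coordinates in an $\F_p$-basis of $A$.

A \emph{deformation} of a field $E$ over $A$ is a homomorphism $\phi:E\to A_\bK$ that reduces to the inclusion. It is \emph{short} if, for each $g\in E$, we have $\pole_v\phi(g)\le\err_v$ at the places where $g$ is integral. Applying this also to $1/g$ gives, at every place,
\begin{equation}\label{eq:poles}
\pole_v\phi(g)\le R\pole_v(g)+\err_v .
\end{equation}
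We identify derivations $E\to\bK$ with deformations over $\F_p[\xi]/(\xi^2)$.

In this section and the next, $y$ denotes a finite set of non-zero elements of a field, closed under inversion. Let $y_v$ be the subset of elements integral at $v$. The derivations $\bk(y)\to\bK$ form a subspace $V_y\subseteq\bK^y$, defined over $\bk(y)$. Those that are integral on $y_v$ form a lattice at $v$.

These lattices make $V_y$ a vector bundle on $\mathbb P^1$, or equivalently a lattice together with a convex body. It splits as $\bigoplus\mathcal O(e_j)$, where the $p^{-e_j}$ are the successive minima. Call a vector \emph{short} if its poles have total degree $o(m)$. The short vectors span the sum $V_y^+$ of the summands with $\lim_\cU e_j/m\ge0$. Moreover, there is $c=c(y)>0$ such that
\begin{equation}\label{eq:gap}
\text{every non-zero vector of $V_y/V_y^+$ has poles of degree at least $cm$.}
\end{equation}

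Saturation gives the following compactness principle. Suppose that every short derivation of $E$ that kills a subset $E'$ also kills $g$. Then for all large enough $y\subseteq E$, every short vector of $V_y$ that kills $y\cap E'$ also kills $g$.

Let $E_y$ be the field generated over $\bk(y)$ by the ratios of the Pl\"ucker coordinates of $V_y^+$. At a place $v$, use the coordinates $y_v$ and pivot on a $v$-adically largest minor. This gives echelon bases for the lattice of $V_y^+$ at $v$ and for its annihilator. Their entries are integral at $v$, and they come from a finite subset of $E_y$ that does not depend on $v$. We call these the \emph{local bases}.

\begin{lem}\label{lem:rigid}
A short derivation $\partial$ of $E_y$ that kills $y$ is zero.
\end{lem}

\begin{proof}
The equations of $V_y$ are killed by $\partial$. So applying $\partial$ to coordinates induces a linear map $V_y^+\to V_y/V_y^+$. Computing in the local bases shows that it takes short vectors to short vectors. By \eqref{eq:gap} it vanishes. Hence $\partial$ kills the entries of an echelon basis of $V_y^+$.
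\end{proof}

\subsection{Local coordinates}
Call a field $L$ \emph{closed} if $E_y\subseteq L$ for all $y\subseteq L$. Let $N(L)$ be the subfield killed by all short derivations of $L$. It contains $L^p$.

\begin{lem}\label{lem:charts}
Let $L$ be closed, let $N=N(L)$ and let $y\subseteq L$. There is a field $E$ with $y\subseteq E\subseteq L$ such that the space $W$ of derivations $E\to\bK$ killing $E\cap N$ has finite dimension $\rho$. For each $\varepsilon>0$ there is a finite set $G$ with $y\subseteq G\subseteq E$, closed under inversion, with the following properties.
\begin{enumerate}
\item[(i)] $W$ embeds in $V_G$ as a subbundle $W_G$ spanned by short vectors.
\item[(ii)] For each $v$ there is a $p$-basis $z_1,\dots,z_\rho\in G_v$ of $E$ over $E\cap N$ such that each $g\in G_v$ has the form
$$
g=\sum_{0\le\alpha_i<p}g_\alpha z^\alpha,\qquad g_\alpha\in E\cap N,\quad\pole_v(g_\alpha)\le2^{p\rho}\ell_v .
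$$
Here the $\ell_v\ge0$ satisfy $\sum_v\ell_v\deg v\le\varepsilon m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cD$ be the $L$-space of derivations $L\to L$ whose restriction to every $y$ lies in $V_y^+$. As $y'\supseteq y$ grows, the images of $V_{y'}^+$ in $V_y$ decrease to a subspace $V_y^\infty$ defined over $L$. The maps between these subspaces are surjective, so the restrictions of $\cD$ span $V_y^\infty$.

The restrictions of short derivations of $L$ also span $V_y^\infty$. Indeed, given a proper subspace, each $V_{y'}$ has a short vector whose restriction avoids it, and we apply saturation. In particular, $N$ is the field killed by $\cD$.

\smallskip\noindent\emph{Step 1: $\cD$ is closed under brackets.}
If a row $(\lambda_g)_{g\in y_v}$ over $L$ annihilates $V_y^+$, then for $\partial,\partial'\in\cD$,
$$
\sum_g\lambda_g[\partial,\partial']g=\sum_g\bigl(\partial'\lambda_g\cdot\partial g-\partial\lambda_g\cdot\partial'g\bigr).
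$$
So for large $y'$, the bracket induces a bilinear map $V_{y'}^\infty\times V_{y'}^\infty\to V_y/V_y^+$. Taking $\lambda$ from the local bases shows that it sends pairs of short derivations to short vectors. It vanishes by \eqref{eq:gap}. As $y$ is arbitrary, $[\partial,\partial']\in\cD$.

\smallskip\noindent\emph{Step 2: the field $E$.}
Let $\rho=\dim V_y^\infty$. Choose $g_1,\dots,g_\rho\in y$ and $\partial_1,\dots,\partial_\rho\in\cD$ with $\partial_ig_j=\delta_{ij}$. Let $E$ be the smallest field containing $y$ and stable under the $\partial_i$.

Let $\cD_0\subseteq\cD$ consist of the derivations that kill the $g_j$, or equivalently $y$. Step~1 gives $[\cD_0,\partial_i]\subseteq\cD_0$, so $\cD_0$ kills $E$ by induction. Thus $\cD|_E$ has basis $\partial_1,\dots,\partial_\rho$. For now, let $W$ denote the $\bK$-span of this basis. It is spanned by restrictions of short derivations of $L$, so (i) holds for every $G$.

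\smallskip\noindent\emph{Step 3: the set $G$.}
By (i), $\lim_\cU(\deg W_G)/m\ge0$. Choose $G$ for which this limit is within $\varepsilon/2$ of its infimum. At each $v$, some $z_1,\dots,z_\rho\in G_v$ have differentials forming a basis of the dual of the lattice of $W_G$. Only finitely many such charts $z$ occur. The dual derivations $\partial/\partial z_i$ lie in $\cD|_E$ and preserve $E$. They commute by Step~1.

Enlarge $G$ to a finite set $G'$ that contains the non-zero iterated derivatives of its elements up to order $p\rho$, in all charts, and their inverses. Let $\ell_v$ be the colength of $W_{G'}$ in $W_G$ at $v$. By the choice of $G$, we have $\sum\ell_v\deg v\le\varepsilon m$. For $g\in G'$,
$$
\pole_v(\partial g/\partial z_i)\le\ell_v+2\pole_v(g).
$$
So the iterated derivatives of elements of $G_v$, up to order $p\rho$, have poles of order at most $2^{p\rho}\ell_v$ at $v$.

\smallskip\noindent\emph{Step 4: $\cD$ is closed under $p$-th powers.}
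By Step~1 and the identities of Jacobson and Hochschild,
$$
(\partial+\partial')^p\equiv\partial^p+\partial'^p,\qquad(a\partial)^p\equiv a^p\partial^p\pmod{\cD}.
$$
So $\partial\mapsto\partial^p|_y$ induces a $p$-linear map $W\to V_y/V_y^+$. By Step~3, it sends a short vector of $W_G$ to a vector with poles of degree at most $(2^{p\rho}\varepsilon+o(1))m$. Neither $\rho$ nor the constant in \eqref{eq:gap} depends on $\varepsilon$, so the map vanishes. As $y$ is arbitrary, $\partial^p\in\cD$.

Now $(\partial/\partial z_i)^p$ lies in $\cD|_E$ and kills $z$, so it vanishes on $E$. Taylor's formula for commuting derivations with vanishing $p$-th powers gives $E=\bigoplus_\alpha(E\cap N)z^\alpha$, with
$$
g_\alpha=\sum_{\beta:\ \alpha_i+\beta_i<p}\frac{(-z)^\beta}{\alpha!\,\beta!}\,\frac{\partial^{\alpha+\beta}g}{\partial z^{\alpha+\beta}} .
$$
This identifies $W$ with the space in the statement, and (ii) follows from Step~3.
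\end{proof}

\subsection{Lifting deformations}

\begin{prop}\label{prop:lift}
Let $L$ be closed, let $A$ be a test ring, and let $\fa\subseteq\fm$ be an ideal whose elements have $p$-th power zero. Let $\phi_0$ be a short deformation of $L$ over $A/\fa$. Let $\psi$ be a short deformation of $N(L)$ over $A$ that agrees with $\phi_0$ modulo $\fa$, and suppose $\psi(g^p)=\phi_0(g)^p$ in $A_\bK$ for all $g\in L$. Then $\psi$ extends to a short deformation of $L$ over $A$ that reduces to $\phi_0$.
\end{prop}

\begin{proof}
Using the filtration $\fa\supseteq\fm\fa\supseteq\cdots$, we may assume $\fm\fa=0$. By saturation, it suffices to take $E$ and $G$ as in Lemma~\ref{lem:charts}, and to find an extension $\phi$ to $E$ such that
\begin{equation}\label{eq:almost}
\pole_v\phi(g)\le C\ell_v+\err_v\qquad(g\in G_v),
\end{equation}
where $C$ depends only on $p$, $\rho$ and $R$.

For each chart $z$, lift $\phi_0(z_i)$ to $\widehat z_i\in A_\bK$ through an $\F_p$-linear section of $A\to A/\fa$. This preserves pole orders, and $\widehat z_i^{\,p}=\psi(z_i^p)$. Hence
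$$
\phi^z(g)=\sum_\alpha\psi(g_\alpha)\widehat z^{\,\alpha}
$$
is a deformation of $E$ that extends $\psi|_{E\cap N}$ and reduces to $\phi_0$. By \eqref{eq:poles} and Lemma~\ref{lem:charts}(ii), it satisfies \eqref{eq:almost} at the places whose chart is $z$.

It remains to glue. Such extensions form a torsor under $W\otimes\fa$. Fix one of them, $\phi'$, and let $\vartheta_v=\phi^{z}-\phi'$, where $z$ is the chart at $v$. By Lemma~\ref{lem:charts}(i), a twist of $W_G$ of degree $o(m)$ has vanishing $H^1$. So there is $\vartheta\in W\otimes\fa$ with $\pole_v(\vartheta-\vartheta_v)\le\err_v$ for all $v$. Then $\phi=\phi'+\vartheta$ satisfies \eqref{eq:almost}.
\end{proof}

\section{Counting by dimension}\label{sec:main}

Suppose Theorem~\ref{thm:main} fails for some $\varepsilon$. Then for infinitely many $m$ we have a scheme $X$ and a number $D$ such that
$$
S_m=\{\sigma\in X(\F_p):\dim_\sigma X\le D\}
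$$
has more than $p^{D+\varepsilon m}$ elements. Pass to a subsequence along which $(\log_p|S_m|)/m\to\delta$ and $D/m\to\delta_0<\delta$.

Choose a generic point of $S$, and regard the coordinates $x_1,\dots,x_n$ as variables. Let $\bk$ be the smallest field closed under taking components that contains $T$, the $T^{m_i}$ and the coefficients of the $f_i$.

\subsection{Orders}
We now record which auxiliary functions can be handled by Proposition~\ref{prop:det}. A variable, taken modulo $\cU$, \emph{has order $\lambda>0$} if this follows in finitely many steps from the rules below.
\begin{enumerate}
\item[(R1)] Each $x_i$ has order $1$. A variable of order $\lambda$ also has every smaller order.
\item[(R2)] If $u$ has order $\lambda$, then $u^p$ has order $p\lambda$ and the components of $u$ have order $\lambda/p$.
\item[(R3)] Suppose that tuples $a,b,g$ satisfy a system whose tangent vectors with $\dot a=0$ give $O(1)$ values of $\dot g$. If $a$ has order $\lambda$ and $b$ has order $\lambda/2$, then $g$ has order $\lambda$.
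\end{enumerate}
A quotient of variables has order $\lambda$ if its numerator and monic denominator, in lowest terms, have order $\lambda$.

Given $y$, write each $u\in y$ as $u'/u''$ in this way. Take generators for the ideal of relations of $y$ over $\bk$ and clear denominators. With the degree bounds $\deg u'$ and $\deg u''$, this gives the \emph{system of $y$}. Each of its tangent vectors defines a global section of $V_y$, by
$$
\partial u=(\dot u'u''-u'\dot u'')/u''^2 .
$$
If $\partial u=0$, then $(\dot u',\dot u'')$ is an $\F_p$-multiple of $(u',u'')$. So (R3) implies the following rule.
\begin{enumerate}
\item[(R4)] Let $a,g\subseteq y$, where $a$ has order $\lambda$ and $y\setminus g$ has order $\lambda/2$. If every short vector of $V_y$ that kills $a$ also kills $g$, then $g$ has order $\lambda$.
\end{enumerate}
In particular, a rational function over $\bk$ in elements of order $\lambda$ has order $\lambda$. Since $u=u'u''^{p-1}/u''^p$, rule (R2) also holds for quotients of variables.

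\begin{lem}\label{lem:sections}
Let $\delta'<\delta$. Suppose that $y$ has order $1$ and contains the non-zero $x_i$. Then, on a member of $\cU$, the global sections $\partial$ of $V_y$ give at least $p^{\delta'm}$ values of $(\partial x_1,\dots,\partial x_n)$.
\end{lem}

\begin{proof}
Suppose not. List the assertions ``$u_j$ has order $\lambda_j$'' that are used to derive the order of $y$, in the sequence in which they are derived, beginning with $(x_1,1),\dots,(x_n,1)$. Append new copies $(x_1,2),\dots,(x_n,2)$. Let $Y$ be this list, and put $\nu(u_j)=\lambda_j(1-j\varepsilon_0)$ for a very small $\varepsilon_0>0$. We check the hypotheses of Proposition~\ref{prop:det} on a member of $\cU$.

Entries obtained from (R2) are of type (a) or (b). Entries obtained from (R3) are of type (c) with $D_u=O(1)$. An entry obtained from (R1) equals another entry with larger $\nu$; for the first $n$ entries we use the last $n$. So it is of type (c) with $D_u=0$.

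For the last $n$ entries, use the system of $y$, together with the equations expressing these entries in terms of $y$. All its variables have large enough $\nu$. We may take $D_{x_i}$ to be the dimension of the space of $\dot x_i$ subject to $\dot x_1=\dots=\dot x_{i-1}=0$. These dimensions sum to at most $\delta'm$. After pigeonholing them, Proposition~\ref{prop:det} shows that a member of $\cU$ has at most $p^{\delta'm+o(m)}$ points in $S_m$. This contradicts \eqref{eq:large}.
\end{proof}

\begin{lem}\label{lem:orderp}
Every field of order $1$ is contained in a closed field of order $1$. If $L$ is closed and has order $1$, then $N(L)$ has order $p$.
\end{lem}

\begin{proof}
If $y$ has order $1$, then so does the finitely generated field $E_y$, by Lemma~\ref{lem:rigid}, compactness and (R4). Iterating countably many times proves the first claim.

For the second, let $\partial$ be a short derivation of $N=N(L)$ that kills $L^p$. Apply Proposition~\ref{prop:lift} with $A=\F_p[\xi]/(\xi^2)$ and $\fa=(\xi)$. It extends $\partial$ to a short derivation of $L$. So $\partial=0$, by the definition of $N$.

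By compactness, each $g\in N$ is therefore killed by all short vectors of some $V_y$, with $y\subseteq N$, that kill $y\cap L^p$. Now $L^p$ has order $p$. So if $N$ has order $\lambda$, then (R4) shows that it has order $\min\{p,2\lambda\}$. Start from $\lambda=1$ and iterate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix $e\ge1$ and $0<\delta'<\delta$, and put $l=\lfloor\delta'm\rfloor$. By Lemma~\ref{lem:orderp} and (R2), there are closed fields of order $1$
$$
\bk(x)\subseteq L_0\subseteq L_1\subseteq\dots\subseteq L_e
$$
such that $L_{i+1}$ contains the components of all elements of $N(L_i)$. Put
$$
A_i=\F_p[\xi_1,\dots,\xi_l]/(\xi)^{2p^{e-i}} .
$$
By Lemma~\ref{lem:sections} and saturation, there is a short deformation $\phi_e$ of $L_e$ over $A_e$ such that the $l$ linear coefficients of $\phi_e(x)$ are linearly independent over $\F_p$.

Suppose that a short deformation $\phi_{i+1}$ of $L_{i+1}$ over $A_{i+1}$ has been constructed. Elements of the kernel of $A_i\to A_{i+1}$ have $p$-th power zero. So
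$$
\psi\Bigl(\sum_{0\le j<p}T^jg_j^p\Bigr)=\sum_{0\le j<p}T^j\phi_{i+1}(g_j)^p
$$
defines a deformation over $A_i$ of the field $L_{i+1}^p(T)$, which contains $N(L_i)$. It is $\bk$-linear because $\bk$ is closed under taking components. It is short because the components of $g$ are integral wherever $g$ is. Proposition~\ref{prop:lift} now lifts $\phi_{i+1}|_{L_i}$ to a short deformation $\phi_i$ of $L_i$ over $A_i$.

We arrive at a solution $\phi_0(x)$ of $f_1=\dots=f_n=0$ over $K\otimes A_0$, at every point $\sigma$ of a member of $\cU$. Apply shortness to $x_i$ and $x_i/T^{m_i}$. This gives a non-zero polynomial $\Delta$ of degree $o(m)$ such that the coefficients of $\Delta\phi_0(x_i)$ are polynomials of degree less than $m_i+m'$, where $\deg\Delta\le m'=o(m)$.

Let $X'$ be the scheme of solutions to $f(w/\Delta)=0$ with $\deg w_i<m_i+m'$. The map $x\mapsto\Delta x$ identifies $X$ with a linear section of $X'$ of codimension $nm'$. Hence $\dim_{\Delta\sigma}X'\le D+o(m)$. Lemma~\ref{lem:mult}, with $R=2p^e$, gives
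$$
\delta'\le\delta_0+\frac{n\log d}{\log(2p^e)} .
$$
Letting $e\to\infty$ and $\delta'\to\delta$ contradicts $\delta_0<\delta$. \qed

\section{Points on curves}\label{sec:curves}

\subsection{Proof of Theorem~\ref{thm:curves}}
If $m+n>r$, cover the box by $q^{m+n-r}$ translates of a box whose two degree bounds sum to $r$. So we may assume $m+n\le r$. Let $X\subseteq\mathbb A^m\times\mathbb A^n$ be defined by
$$
\Phi(x+s_1,y+s_2)\equiv0\Mod F .
$$
After reducing the coefficients modulo $F$ and introducing the quotient as an unknown, Theorem~\ref{thm:main} applies with all degrees $O(r)$. It therefore suffices to show that $\dim X\le1$.

Suppose $X$ has a geometric component of dimension $j\ge2$. Let $V$ be its closure in $\mathbb P^m\times\mathbb P^n$, and let $H_1,H_2$ be the pullbacks to $V$ of the two hyperplanes at infinity. A common point of $H_1$ and $H_2$ would give non-zero $x,y\in\overline\F_q[T]$, of degrees less than $m$ and $n$, with $x^ay^b\equiv0\Mod F$. In both cases of the theorem this forces $F\mid xy$, which is impossible since $\deg xy<r$. Hence $H_1^{j-1}\cdot H_2=0$.

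On the other hand, both projections of $X$ have finite fibres. In case (i), each of $x$ and $y$ determines the other modulo $F$. In case (ii), each leaves finitely many choices for the value of the other at every root of $F$. So $H_1$ and $H_2$ are nef, with $H_1^j>0$ and $H_2^j>0$. The Khovanskii--Teissier inequality \cite[Theorem~1.6.1 and Remark~1.6.5]{Laz} gives
$$
(H_1^{j-1}\cdot H_2)^j\ge(H_1^j)^{j-1}(H_2^j)>0,
$$
a contradiction. \qed

\section{Kloosterman equations and modular roots}\label{sec:energy}

\subsection{Proof of Theorem~\ref{thm:energy}}
By Minkowski's inequality, removing $0$ from $\cS$ changes $E_k(\cS)^{1/(2k)}$ by at most $1$. So we may assume $0\notin\cS$. For $u\in\cS^k$, define $t(u)$ by
$$
q^{t(u)}=\Bigl|\Bigl\{w\in\cI_m^k:\ \sum_{i=1}^kw_iu_i^{1-j}\equiv0\Mod F\Bigr\}\Bigr| .
$$
For $\lambda\in\cI_r$, consider the system
$$
u_i^j\equiv x_i+s\Mod F,\qquad u_1+\dots+u_k=\lambda,
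$$
with $x_i\in\cI_m$ and $u_i\in\cI_r$, clearing denominators if $j<0$. Its linearisation is $ju_i^{j-1}\dot u_i\equiv\dot x_i$ and $\sum\dot u_i=0$. So the tangent space at a solution $u\in\cS^k$ has dimension $t(u)$, and this bounds the local dimension.

Let $N_t(\lambda)$ count the $u\in\cS^k$ with sum $\lambda$ and $t(u)=t$. Theorem~\ref{thm:main} gives $N_t(\lambda)\le q^{t+o(r)}$. By the Cauchy--Schwarz inequality,
$$
E_k(\cS)\le(km+1)\sum_{t}\sum_{\lambda}N_t(\lambda)^2\le q^{o(r)}\sum_{u\in\cS^k}q^{t(u)} .
$$

Pair residues $a,w$ modulo $F$ by taking the coefficient of $T^{-1}$ in $aw/F$. The orthogonal complement of $\cI_m$ is then $\cI_{r-m}$. Orthogonality of additive characters gives
$$
\sum_{u\in\cS^k}q^{t(u)}=q^{km-r}\sum_{a\bmod F}R(a)^k,
$$
where $R(a)$ counts the $u\in\cS$ such that $au^{1-j}$ is congruent to some $y\in\cI_{r-m}$.

We have $R(0)=|\cS|\ll q^m$. If $a\ne0$, then each $u$ counted by $R(a)$ gives a solution to
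$$
(x+s)^{|j-1|}y^{|j|}\equiv a^{|j|}\Mod F,\qquad(x,y)\in\cI_m\times\cI_{r-m},
$$
and each solution arises from at most $|j|$ values of $u$. Theorem~\ref{thm:curves}(ii) shows that $R(a)\le q^{o(r)}$. Therefore
$$
E_k(\cS)\le q^{km-r+o(r)}\bigl(q^{km}+q^r\bigr),
$$
as required. \qed

\end{document}
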